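\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Perpetual Libration in Almost All Mean Motion Resonances of the Planetary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatial Newtonian problem of one large body and any number of small ones. We prove that almost every mean motion resonance, of any multiplicity, is maintained for all time on a set of initial conditions of positive measure, for most small masses. Almost every complete resonance also contains linearly stable relative periodic orbits. Moreover every admissible system of relations of Laplace type, without exception, holds exactly on a set of positive measure. A main step is to show that no critical term is missing from the normal form, at whichever order in the masses it is due to appear. This is deduced from the monodromy of the Laplace coefficients.
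\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mean motions of Io, Europa and Ganymede satisfy $\bar\nu_1-3\bar\nu_2+2\bar\nu_3=0$. Without the mutual attraction of the satellites this would be an event of probability zero. Laplace explained it by a term of second order in the masses, which makes the angle $\lambda_1-3\lambda_2+2\lambda_3$ librate. De Sitter \cite{dS} found linearly stable periodic orbits of the planar four-body problem in the $4:2:1$ resonance. Broer and Zhao \cite{BZ}, and then Broer and Han{\ss}mann \cite{BH}, surrounded these orbits with librating KAM tori, using the masses as parameters. Behind these works lies a general question: \emph{which relations among mean motions can gravitation maintain forever, with positive probability?}

Arnold's theorem on planetary motions, completed by Herman and F\'ejoz and by Chierchia and Pinzari \cite{Ar,Fe,CP}, allows any number of bodies in space, but its tori avoid the resonances. Inside resonances, invariant tori have been found in particular cases, such as the horseshoe motions of two planets \cite{NPR} and an averaged model of a $3:1$ resonance \cite{DLS}. Symmetric periodic orbits are known for any number of planets in the plane, with sufficient conditions for the linear stability of some of them \cite{Ku}. The theory of secondary tori of Biasco and Chierchia \cite{BC} treats simple resonances of generic perturbations of non-degenerate systems. The planetary problem is degenerate, and its perturbation is given. Conditions of this kind on its Fourier coefficients are delicate even in the restricted three-body problem \cite{FZ}.

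From the point of view of averaging, the $4:2:1$ resonance is special: its critical terms are of first order in the masses and in the eccentricities, and can be written down. A resonance among $s$ bodies first appears at order $s-1$ in the masses, and one has to know that its coefficient does not vanish. Several such terms must then be balanced against each other and against the secular motions. We carry this out for any number of bodies.

Let $n\ge2$ planets (or satellites) of masses $\mu m_1,\dots,\mu m_n$ move in space around a body of mass $1$. We denote their Keplerian frequencies by $\nu_i=a_i^{-3/2}$, their mean anomalies by $l_i$, the longitudes of their pericentres by $\varpi_i$, and their mean longitudes by $\lambda_i=l_i+\varpi_i$. A \emph{resonance} is a subgroup $\Lambda\subset\Z^n$ such that $\Z^n/\Lambda$ is torsion free and
$$\cC_\Lambda=\{\nu\in\R^n:\ \nu_1>\dots>\nu_n>0,\ k\cdot\nu=0\text{ for all }k\in\Lambda\}$$
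is not empty. Its \emph{multiplicity} is its rank $d$, and it is \emph{complete} if $d=n-1$.

For $k\in\Lambda$, let $s(k)$ be the number of non-zero entries and $r(k)=|\sum k_i|$ the \emph{order}. The pair $(s(k),r(k))$ is the \emph{weight} of $k$, and weights are compared lexicographically. A \emph{circuit} is a non-zero vector of $\Lambda$ with minimal support and coprime entries, taken up to sign. We call $\Lambda$ \emph{regular} if
\begin{itemize}
\item every circuit has $r\ge1$, and every circuit with $s=2$ has $r\ge3$;
\item different circuits have different weights.
\end{itemize}
For instance, every simple resonance of non-zero order among three or more bodies is regular. So is the $5:2$ resonance of two planets, in the presence of any number of others.

A statement holds \emph{for most small masses} if it holds for $m$ in a subset of $(0,1)^n$ whose measure tends to $1$ as $\mu\to0$. A motion is \emph{$\varepsilon$-close to $\nu^*$} if at all times $|\nu-\nu^*|$, the inclinations and the differences $|\varpi_i-\varpi_j|$ are less than $\varepsilon$, and the eccentricities lie in $(0,\varepsilon)$.

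\begin{theo}\label{A}
For each multiplicity, the regular resonances have density one among all resonances. Let $\Lambda$ be regular, $\nu^*\in\cC_\Lambda$ and $\varepsilon>0$.
\begin{enumerate}
\item For most small masses, the spatial $(1+n)$-body problem has a set of positive measure of quasi-periodic motions, lying on invariant Lagrangian tori and $\varepsilon$-close to $\nu^*$, with the following property. If $k\in\Lambda$, the critical argument $k\cdot l$ stays within $\varepsilon|k|$ of a constant for all time. If $k\in\Z^n\setminus\Lambda$, it circulates.
\item If $\Lambda$ is complete, then for almost every $m$ and all sufficiently small $\mu$ there is a planar motion with the same properties which is periodic in a rotating frame and linearly stable in space.
\end{enumerate}
\end{theo}

Density is defined in Proposition \ref{density}. Linear stability means that, after reduction by the rotations about the vertical axis and restriction to the energy level, the return map has simple eigenvalues on the unit circle.

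Relations of order zero, like that of Laplace, are not regular. For them we need no arithmetic hypothesis at all.

\begin{theo}\label{B}
Let $\Lambda$ be any resonance all of whose vectors have order zero, $\nu^*\in\cC_\Lambda$ and $\varepsilon>0$. For most small masses, there is a set of positive measure of quasi-periodic motions, $\varepsilon$-close to $\nu^*$, along which every angle $k\cdot\lambda$, $k\in\Lambda$, stays within $\varepsilon|k|$ of a constant. In particular the mean motions $\bar\nu_i$, that is, the average rates of the $\lambda_i$, satisfy exactly
$$k\cdot\bar\nu=0\quad\text{for all }k\in\Lambda.$$
For almost every $m$ and all sufficiently small $\mu$, there is also a linearly stable relative periodic orbit with these properties.
\end{theo}

Thus, for three planets, any given positive rational number is the value of $(\bar\nu_1-\bar\nu_2)/(\bar\nu_2-\bar\nu_3)$ with positive probability. The motions of Theorem \ref{B} lie in a complete resonance of high order containing $\Lambda$. Our last result shows that Laplace's own mechanism, which needs no locked pair of bodies, also acts forever. Such librations are called \emph{pure} in \cite{Go}.

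\begin{theo}\label{C}
Let $n\ge3$, and let $p,q\ge1$ be integers such that $p+q+1$ does not divide $pq$. Let $\Lambda$ be the resonance of rank one containing $(p,-p-q-1,q+1,0,\dots,0)$, and let $\nu^*\in\cC_\Lambda$ satisfy $p\nu_1^*=(p+1)\nu^*_2$. Then conclusion (1) of Theorem \ref{A} holds, and along these motions
$$|p\lambda_1-(p+q+1)\lambda_2+(q+1)\lambda_3-\pi|<\varepsilon\quad\text{for all time.}$$
\end{theo}

The case $p=q=1$, $n=4$ corresponds to Io, Europa, Ganymede and Callisto in space.

The results have the following limits. Theorem \ref{A} excludes two-body resonances of order one or two, so it does not contain De Sitter's orbits. The exceptional masses are shown to have density zero at the origin, not measure zero. We give no estimate of how small $\mu$ must be.

The use of the masses as parameters, with frequencies on several scales, is taken from \cite{BZ}. The addition of commuting terms to the Hamiltonian is a device of Herman \cite{Fe}. Expansions of two-body critical terms are classical (see \cite{MD,Vi,FZ}), and three-body terms were computed in \cite{NM}.

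Section \ref{S2} sets up the normal form. Section \ref{S3} proves that its critical terms do not vanish, and Section \ref{S4} studies the secular frequencies as functions of the masses. Relative equilibria and periodic orbits are constructed in Section \ref{S5}, and the tori around them in Section \ref{S6}. Theorem \ref{A} is proved in Section \ref{S7}, and Theorems \ref{B} and \ref{C} in Section \ref{S8}.

\section{Formulation: The $(1+n)$-Body Problem near a Resonance}\label{S2}

\subsection{Canonical Heliocentric Coordinates}
We reduce by the translations and divide the momenta and the Hamiltonian by $\mu$. This gives $F=F_{Kep}+\mu F_{pert}$, with
$$F_{Kep}=\sum_i\Bigl(\frac{|p_i|^2}{2m_i}-\frac{m_i}{|q_i|}\Bigr),\qquad F_{pert}=\frac12\sum_i|p_i|^2+\sum_{i<j}f_{ij},\qquad f_{ij}=p_i\cdot p_j-\frac{m_im_j}{|q_i-q_j|}.$$
The two terms of $f_{ij}$ are its \emph{indirect} and \emph{direct} parts. All elliptic elements refer to $F_{Kep}$. Let $G_i$ be the angular momentum of planet $i$, $H_i$ its vertical component, and $\Omega_i$ the longitude of the node. The Poincar\'e variables
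$$L_i=m_i\sqrt{a_i},\qquad\lambda_i,\qquad x_i=\sqrt{L_i-G_i}\,e^{\ii\varpi_i},\qquad y_i=\sqrt{G_i-H_i}\,e^{\ii\Omega_i}$$
are analytic and canonical near the circular, horizontal, prograde motions. We also use $z_i=\sqrt{2/L_i}\,x_i=e_ie^{\ii\varpi_i}(1+O(e_i^2))$. The Hessian of $F_{Kep}(L)$ is $-\operatorname{diag}(3/(m_ia_i^2))$. The vertical component of the total angular momentum $C$ is $C_3=\sum L_i-|x|^2-|y|^2$.

\subsection{Introduction of Two Auxiliary Parameters}
For $\delta\in\R^2$ we set
$$F^\delta=F+\mu\delta_1C_3+\mu\delta_2(C_1^2+C_2^2).$$

\begin{lem}\label{commute}
An invariant Lagrangian torus of $F^\delta$ with a dense linear flow is invariant for $F$, with a linear flow. The mean anomalies are the same functions of time for both flows.
\end{lem}

\begin{proof}
Since $F$ is an integral of $F^\delta$, it is constant on the torus. As the torus is Lagrangian, the vector field of $F$ is tangent to it. This field commutes with a dense linear flow, so it is constant. Finally, the two flows differ by rotations of space, which do not change the mean anomalies.
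\end{proof}

\subsection{Elimination of the Fast Angles}
We call $\nu^0\in\cC_\Lambda$ \emph{Diophantine} if, for some $c,\tau>0$, we have $|k\cdot\nu^0|\ge c|k|^{-\tau}$ for all $k\in\Z^n\setminus\Lambda$. Almost every point of $\cC_\Lambda$ is Diophantine. We fix one, and let $L^0=L^0(m)$ be the corresponding actions. By the \emph{harmonic} $k$ we mean the term in $e^{\ii k\cdot\lambda}$.

\begin{prop}\label{normal}
There are unique formal series $\chi=\sum_{j\ge1}\mu^j\chi_j$ and $N=F_{Kep}+\sum_{j\ge1}\mu^jN_j$ such that all harmonics of $N$ lie in $\Lambda$, no harmonic of $\chi$ does, and the time-one map $\Phi$ of $\chi$ satisfies $F^\delta\circ\Phi=N$. The $\chi_j$ and $N_j$ are formal power series in $L-L^0$, with coefficients analytic in the other variables and in $(m,\delta)$. They are even in $y$ and invariant under rotations about the vertical. Each is a sum of functions involving at most $j+1$ planets.

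If we keep only $j\le M$, and truncate $\chi_j,N_j$ at degree $2M$ in $L-L^0$, then $\Phi$ is analytic, symplectic and $O(\mu)$-close to the identity, and
\begin{equation}\label{remainder}
F^\delta\circ\Phi=N+O\bigl((\mu+|L-L^0|)^M\bigr).
\end{equation}
\end{prop}

\begin{proof}
At order $\mu^j$ the equation is $\{F_{Kep},\chi_j\}+Q_j=N_j$. Here $Q_1=(F^\delta-F_{Kep})/\mu$, and $Q_j$ is a sum of iterated brackets of $Q_1$, of the $\{F_{Kep},\chi_i\}$ and of the $\chi_i$, with indices less than $j$ and adding up to $j$. The harmonics of $Q_j$ in $\Lambda$ go into $N_j$. The others are divided by $\ii k\cdot\nu(L)$, expanded at $L^0$; the Diophantine condition makes each Taylor coefficient analytic. The symmetries are preserved. A bracket vanishes unless its two arguments share a planet, which gives the bound $j+1$ by induction. Each bracket lowers the degree in $L-L^0$ by at most one, which gives \eqref{remainder}.
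\end{proof}

Rotation invariance and the bound on the number of planets show that
\begin{equation}\label{size}
\text{the harmonic $k\ne0$ of $N$ is }\ O\bigl(\mu^{s(k)-1}|(x,y)|^{r(k)}\bigr).
\end{equation}

\section{Calculation of the Critical Terms}\label{S3}

Let $k$ be a circuit with support $S$ and weight $(s,r)$. We choose its sign so that $\sum k_i=-r$. In this section $y=0$, so the term in $\delta_2$ disappears.

A term of $N_{s-1}$ which involves all the planets of $S$ is built from $s-1$ functions $f_{ij}$, whose pairs $\{i,j\}$ form a tree on $S$. In the variables $(a,\lambda,z)$, each $f_{ij}$ has the factor $m_im_j$, and each bracket in the variables of planet $i$ has the factor $1/m_i$. By rotation invariance, the coefficient of $e^{\ii k\cdot\lambda}$ in $N_{s-1}$ at $L=L^0$ is therefore
$$\Bigl(\prod_{i\in S}m_i\Bigr)\bigl(P_k(z)+O(|z|^{r+2})\bigr),$$
where $P_k$ is a homogeneous polynomial of degree $r$ in the $z_i$, $i\in S$. It does not depend on $\bar z$ or on the masses. Let $j=\min S$ and $c=\max S$, and let $p_k(\nu^0)$ be the coefficient of $z_j^r$ in $P_k$.

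\begin{theo}\label{nonvanishing}
For every circuit $k$, we have $p_k(\nu^0)\ne0$ for almost every $\nu^0\in\cC_\Lambda$. If $s=2$, this holds for every $\nu^0$.
\end{theo}

\subsection{Two Bodies}
Let $\vartheta_i$ be the polar angle of $q_i$. Write $\alpha_{ii'}=a_i/a_{i'}$ for $i<i'$, and $D=\alpha\,\partial_\alpha$. The Laplace coefficients $b^{(h)}=b^{(h)}_{1/2}$ are defined by
$$\frac1{|q_j-q_c|}=\frac1{2|q_c|}\sum_{h\in\Z}b^{(h)}\Bigl(\frac{|q_j|}{|q_c|}\Bigr)e^{\ii h(\vartheta_j-\vartheta_c)}.$$
For $h\ge0$, the function $b^{(h)}=b^{(-h)}$ is a positive multiple of $\alpha^h\,{}_2F_1(\frac12,h+\frac12;h+1;\alpha^2)$.

We treat $z_j$ and $\bar z_j$ as independent variables and set $\bar z_j=0$. Let $v$ be the exponential of $\ii$ times the eccentric longitude of planet $j$, and let $T=z_j/(2v)$. The formulas of elliptic motion become
$$|q_j|=a_j(1-T),\qquad e^{\ii\vartheta_j}=v(1-T),\qquad e^{\ii\lambda_j}=ve^{T},\qquad d\lambda_j=(1-T)\frac{dv}{\ii v}.$$
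Taking a residue in $v$, we find that the coefficient of $z_j^re^{\ii k_j\lambda_j}$ in $1/|q_j-q_c|$ is
\begin{equation}\label{newcomb}
\frac{e^{-\ii h\vartheta_c}}{2|q_c|}\,\bigl(Q(D)b^{(h)}\bigr)\Bigl(\frac{a_j}{|q_c|}\Bigr),\qquad h=k_j+r,
\end{equation}
where $2^rQ(D)$ is the coefficient of $T^r$ in $(1-T)^{D+h+1}e^{-k_jT}$. The polynomial $Q$ has degree exactly $r$.

Suppose $s=2$. Then $k_j\ge1$ and $h=-k_c\ge2$. Hence $(-1)^rQ$ is positive at all non-negative integers. Since $b^{(h)}$ has non-negative Taylor coefficients, \eqref{newcomb} is not zero. The indirect part does not contribute, because at $z_c=0$ it contains only $e^{\pm\ii\lambda_c}$. This proves Theorem \ref{nonvanishing} for $s=2$.

\subsection{Algebraic Independence of the Laplace Coefficients}
We use the following classical facts about the hypergeometric equations of the $b^{(h)}$.
\begin{itemize}
\item They are singular only at $\alpha^2=0,1,\infty$. Both exponents at $\alpha^2=1$ are zero, and $b^{(h)}$ has a logarithmic singularity there.
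\item For $h=0$ (Legendre's equation, in the variable $\alpha^2$), the monodromy group is Zariski dense in $SL_2(\C)$. A loop around $\alpha^2=1$ acts by a non-trivial unipotent matrix.
\item Every $D^ib^{(h)}$ is a linear combination of $b^{(0)}$ and $Db^{(0)}$ over $\Q(\alpha)$.
\end{itemize}
The analytic continuations of $b^{(h)}$ span the solutions of its equation. So if we replace $b^{(0)}$ by an arbitrary solution of Legendre's equation, the expression for $b^{(h)}$ yields an arbitrary solution of the equation for $b^{(h)}$.

Consider a real affine line $\nu(u)$ in $\R^S$, where $\nu(0)$ has positive, strictly decreasing entries. We call it \emph{good} if no ratio $\nu_i/\nu_{i'}$ is constant and the polynomials $\nu_i^2+\nu_{i'}^2$, $i<i'$, are pairwise non-proportional. Let $\Sigma$ be the compact Riemann surface of the functions $\sqrt{a_i}=\nu_i(u)^{-1/3}$.

For each pair $i<i'$ there is a point $o_{ii'}\in\Sigma$ where $(\nu_{i'}/\nu_i)^{1/3}=-\ii$. It lies over a non-real root of $\nu_i^2+\nu_{i'}^2$, and $\alpha_{ii'}^2-1$ is a local coordinate centred at it. A non-zero real affine function of $u$ cannot vanish there, and neither can the polynomial of another pair. Hence
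\begin{equation}\label{regularpoint}
\text{at $o_{ii'}$, every other pair has }\ \alpha^2\ne0,1,\infty.
\end{equation}

\begin{lem}\label{independence}
Along a good line, the functions $b^{(0)}(\alpha_{ii'})$ and $Db^{(0)}(\alpha_{ii'})$, for $i<i'$ in $S$, are algebraically independent over $\C(\Sigma)$.
\end{lem}

\begin{proof}
We use an argument of Goursat type (cf.\ \cite[\S1.8]{Ka}). Pull back Legendre's equation to $\Sigma$ by each of the maps $\alpha_{ii'}^2$. Let $\mathcal G\subset\prod SL_2(\C)$ be the Zariski closure of the joint monodromy group. Each map is non-constant, so the monodromy in each factor has finite index in that of Legendre's equation. Thus $\mathcal G$ projects onto each factor, and its intersection with a factor is normal in that factor. By \eqref{regularpoint}, a loop around $o_{ii'}$ gives a non-trivial unipotent element of this intersection. Hence $\mathcal G=\prod SL_2(\C)$.

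A polynomial relation is preserved by the monodromy, and so by $\mathcal G$. It therefore holds for arbitrary non-zero solutions, chosen independently for the different pairs. Their values and derivatives at a generic point are arbitrary, so the relation is trivial.
\end{proof}

\subsection{Three or More Bodies}
We now prove Theorem \ref{nonvanishing} for $s\ge3$.

\emph{Step 1: The form of $p_k$.} Each bracket lowers the degree in $(x,\bar x)$ by at most two. So only harmonics of bounded order of the $f_{ii'}$ contribute to $p_k$. On a given tree they must add up to $k$, and removing the leaves one at a time shows that there are finitely many choices.

Thus $p_k$ is a finite sum of products. Each product has, for every edge of a tree, either one factor $D^ib^{(h)}$ (direct part) or none (indirect part). Its coefficient is rational in the $\sqrt{a_i}$. The denominators are made of the $\sqrt{a_i}$ and of divisors $k'\cdot\nu$, where $k'\ne0$ is supported in a proper subset of $S$. These divisors do not vanish at $\nu^0$, because $k$ is a circuit. For the same reason $\Lambda^\perp$ projects onto the hyperplane $k^\perp\subset\R^S$. By analyticity it suffices to show that $p_k\not\equiv0$ on one line of $k^\perp$ through the projection of $\nu^0$.

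A generic such line is good. Indeed, no ratio is constant on $k^\perp$, since $s\ge3$. Suppose that $\nu_a^2+\nu_b^2$ and $\nu_{a'}^2+\nu_{b'}^2$ are proportional on $k^\perp$. Then some form $\nu_a+\ii\nu_b-\zeta(\nu_{a'}\pm\ii\nu_{b'})$ is a non-zero complex multiple of $k\cdot\nu$. For disjoint pairs this gives $k_b/k_a=\ii$. For overlapping pairs, say $a=a'$, it forces $\zeta$ to be real and $1-\zeta$ to be imaginary and non-zero. Both are impossible.

We fix a good line. By Lemma \ref{independence}, $p_k$ is a polynomial in independent variables, two for each pair. Let $p_k^\star$ be its part of degree one in the variables of every pair $\{i,c\}$. This is exactly the contribution of the direct parts on the star with centre $c$. It suffices to prove that $p_k^\star\not\equiv0$.

\emph{Step 2: The contribution of the star.} We apply the construction of Proposition \ref{normal} to $F_{Kep}+\sum_{i\in S\setminus\{c\}}\mu_if_{ic}$, keeping only the direct parts, with independent couplings $\mu_i$. We need the coefficient of $\prod\mu_i$. Put $S'=S\setminus\{j,c\}$. Differentiating the conjugacy with respect to $\mu_j$, at $\mu_j=0$, gives
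$$\partial_{\mu_j}N=f_{jc}\circ\Phi+\{N,W\},$$
where $W$ is a series of brackets of $\chi$ and $\partial_{\mu_j}\chi$.

At $\mu_j=0$ the harmonics of $N$ belong to $\Lambda$ and are supported in $S\setminus\{j\}$. So $N$ does not depend on $\lambda$. In $W$, the harmonic $k$ occurs only with all the factors $\mu_i$, $i\in S'$. Its contribution therefore comes from the bracket with $F_{Kep}$. This bracket has the factor $k\cdot\nu$, and vanishes at $L^0$. Hence $p_k^\star$ can be read off from $f_{jc}\circ\Phi$.

At $\mu_j=0$ the map $\Phi$ does not act on planet $j$. So we only have to substitute $\log|q_c|\circ\Phi$ and $\vartheta_c\circ\Phi$ in \eqref{newcomb}, and expand in the $\mu_i$. A derivative in $\log|q_c|$ acts as $-(D+1)$, and a derivative in $\vartheta_c$ acts as a constant. We obtain
\begin{equation}\label{star}
p_k^\star=\sum_{a=0}^{r+s-2}R_a\,D^ab^{(h)}(\alpha_{jc}),\qquad R_{r+s-2}=\frac{\mathrm{const}}{a_c}\prod_{i\in S'}\varrho_i,\qquad\mathrm{const}\ne0.
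\end{equation}
The $R_a$ involve only the Laplace coefficients of the pairs $\{i,c\}$, $i\in S'$, and have denominators as in Step 1. The number $\mu_im_i\varrho_i$ is the coefficient of $e^{\ii k_i(\lambda_i-\lambda_c)}$ in the first-order perturbation of $\log|q_c|$ by planet $i$, both orbits being circular.

To compute $\varrho_i$, consider a force function $U=B(|q_c|)e^{\ii k_i(\lambda_i-\vartheta_c)}$. It perturbs the angular momentum per unit mass by $U/(\nu_c-\nu_i)$. The radial perturbation $\Delta$ then satisfies $\ddot\Delta+\nu_c^2\Delta=\partial_{|q_c|}U+2\nu_cU/(a_c(\nu_c-\nu_i))$. Hence
\begin{equation}\label{response}
\varrho_i=\frac{a_cB'(a_c)+2\nu_cB(a_c)/(\nu_c-\nu_i)}{a_c^2\bigl(\nu_c^2-k_i^2(\nu_c-\nu_i)^2\bigr)},\qquad B(a)=\frac1{2a}\,b^{(k_i)}\Bigl(\frac{a_i}a\Bigr).
\end{equation}

\emph{Step 3: A pole.} Suppose that $p_k^\star\equiv0$. By Lemma \ref{independence}, the identity persists near $o_{jc}$ when the Laplace coefficients are replaced by arbitrary solutions, independently for the different pairs. By \eqref{regularpoint}, and because no divisor vanishes at a non-real value of $u$, all the $R_a$ are holomorphic at $o_{jc}$.

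For $i\in S'$, we replace $b^{(k_i)}$ by a solution with a simple zero at this point. By \eqref{response}, $R_{r+s-2}$ is then non-zero there. For the pair $\{j,c\}$ we take a solution with a logarithmic singularity. Its $a$-th derivative has exact order $(\alpha_{jc}^2-1)^{-a}$ for $a\ge1$. Since $r+s-2\ge1$, the last term of \eqref{star} dominates all the others. This contradiction proves Theorem \ref{nonvanishing}. \qed

\section{The Secular Frequencies as Functions of the Masses}\label{S4}

A resonance constrains the semi major axes, so we cannot vary them as in \cite{Fe,CP}. We fix them arbitrarily, and use $L_i=m_i\sqrt{a_i}$ as mass parameters. For $i<j$ let
$$w_{ij}=w_{ji}=\frac{\sqrt{\alpha_{ij}}\;b_{3/2}^{(1)}(\alpha_{ij})}{4a_j^2},\qquad w'_{ij}=w'_{ji}=\frac{\sqrt{\alpha_{ij}}\;b_{3/2}^{(2)}(\alpha_{ij})}{4a_j^2}.$$
One has $0<w'_{ij}<w_{ij}$. Moreover $w_{ij}$ increases strictly with $a_i$ and decreases strictly with $a_j$. Define the matrices
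$$\cA_{ii}=\cB_{ii}=\sum_{j\ne i}w_{ij}L_j,\qquad \cA_{ij}=-w'_{ij}L_j,\qquad \cB_{ij}=-w_{ij}L_j\quad(i\ne j).$$
By the theory of Laplace and Lagrange \cite{Fe,MD}, the average of $F_{pert}$ over $\lambda$ is
$$h_1(L)-\langle x,\tilde{\cA}x\rangle+\langle y,\tilde{\cB}y\rangle+O(|(x,y)|^4),$$
where $\tilde{\cA},\tilde{\cB}$ are the symmetric conjugates of $\cA,\cB$ by $\operatorname{diag}\sqrt{L_i}$.

Let $g_1,\dots,g_n$ be the eigenvalues of $\cA$. By the Perron--Frobenius theorem, the smallest one, $g=g_n$, is simple and has a positive eigenvector $\hat z(m)$. We normalize it by $\frac12\sum L_i\hat z_i^2=1$. It is analytic on the set of all positive masses. Let $s_1,\dots,s_{n-1},0$ be the eigenvalues of $\cB$. The quadratic part of $C_1^2+C_2^2$ is $2|\sum\sqrt{L_i}\,y_i|^2$. So the term in $\delta_2$ replaces the eigenvalue $0$ by $s_n=2\delta_2\sum L_i$, and leaves the others unchanged.

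\begin{prop}\label{secular}
Let $a_1<\dots<a_n$ be arbitrary.
\begin{enumerate}
\item The only linear relations with constant coefficients among local branches of $g_1,\dots,g_n$, $s_1,\dots,s_{n-1}$ are the multiples of Herman's relation $\sum g_i=\sum_{i<n}s_i$.
\item If $p_k\ne0$, then $P_k(\hat z(m))\ne0$ for almost every $m$.
\end{enumerate}
\end{prop}

\begin{proof}
We continue the eigenvalues, through complex masses, to a neighbourhood of $L^\infty=(0,\dots,0,1)$. At this point both matrices have the simple spectrum $0<w_{1n}<\dots<w_{n-1,n}$. The eigenvalues are holomorphic nearby, and we label them so that $g_i(L^\infty)=s_i(L^\infty)=w_{in}$ for $i<n$.

Suppose that only $L_j$ and $L_n$ are non-zero. Then
\begin{equation}\label{plane}
g_i=s_i=w_{ij}L_j+w_{in}L_n\quad(i\ne j,n),\qquad g_j+g_n=s_j=w_{jn}(L_j+L_n).
\end{equation}
On the other hand $(g_j-g_n)^2=w_{jn}^2(L_j-L_n)^2+4w_{jn}'^2L_jL_n$ is not the square of a linear form. So if $\sum u_ig_i+\sum v_is_i$ is linear in $L$, then all the $u_i$ are equal.

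In particular the characteristic polynomial of $\cA$ is irreducible, since the sum of the roots of a factor is linear. Hence, for each $j<n$, the line $\C\hat z$ can be continued to the eigenline of $g_j$. At $L^\infty$ this is the $j$-th coordinate axis. If $P_k(\hat z)\equiv0$, then taking $j=\min S$ gives $p_k=0$. This proves (2).

For (1), we subtract a multiple of Herman's relation and are left with $\sum_{i<n}v_is_i=0$. By \eqref{plane},
\begin{equation}\label{linear}
\sum_{i<n}v_iw_{in}=0,\qquad \sum_{i\ne j,n}v_i(w_{ij}-w_{in})=0\quad(j<n).
\end{equation}
For $j=n-1$, all the coefficients in the second equation are positive. It is therefore enough to show that $v_1=\dots=v_{n-2}$, and we may assume $n\ge4$.

Suppose that only $L_i,L_j,L_n$ are non-zero, with $i<j<n$. Then $s_i+s_j$ and all the other eigenvalues of $\cB$ are linear, and $(s_i-s_j)^2$ is a quadratic form. Its values on the three coordinate planes show that it equals
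$$X^2+Y^2+Z^2-2XY-2YZ-2ZX,$$
where $X=(w_{ij}-w_{in})L_i$, $Y=(w_{jn}-w_{ij})L_j$ and $Z=(w_{in}-w_{jn})L_n$. It has rank three unless $w_{ij}=w_{jn}$, in which case we call the pair $i<j$ \emph{exceptional}. Thus $v_i=v_j$ for all other pairs.

By monotonicity, an index forms an exceptional pair with at most one smaller index and at most one larger index. So the exceptional pairs form disjoint paths. If $n\ge5$, the complementary graph on $\{1,\dots,n-1\}$ is connected, and we are done. If $n=4$, it is connected unless both $\{1,2\}$ and $\{2,3\}$ are exceptional. In that case $v_1=v_3$ and $w_{23}=w_{34}$. Equation \eqref{linear} with $j=2$ then gives $v_1=0$, and the first equation gives $v_2=0$.
\end{proof}

\section{Relative Equilibria and Periodic Orbits}\label{S5}

A basis $k^1,\dots,k^d$ of $\Lambda\otimes\Q$ made of circuits is \emph{dominant} if it has the following property: whenever $k^a$ occurs in the expansion of a vector $k\in\Lambda$ not proportional to $k^a$, the weight of $k$ is strictly larger than that of $k^a$. In this section and the next, we assume that $\nu^0$ is Diophantine and that
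\begin{itemize}
\item[(H1)] $\Lambda$ has a dominant basis, and has no vector with $s=2$ and $r\le2$.
\end{itemize}
From now on $N$ is the normal form truncated at a large order $M$, to be chosen last.

\subsection{Coordinates and the Small Parameter}
Let $\hat x$ be the unit vector with components $\sqrt{L_i^0/2}\,\hat z_i$. We write
$$x=e^{\ii\varpi}\bigl(\sqrt R\,\hat x+\tilde x\bigr),\quad \tilde x\perp\hat x,\qquad y=e^{\ii\varpi}\tilde y,\qquad \sigma_i=\lambda_i-\varpi,\qquad u=(\tilde x,\tilde y).$$
Then $(L,\sigma)$, $(C_3,\varpi)$ and $u$ are canonical coordinates, with $R=\sum L_i-C_3-|u|^2$, and $N$ does not depend on $\varpi$.

Let $(v^j)$ be a basis of $\Z^n\cap\Lambda^\perp$, and choose real vectors $f^a$ with $k^b\cdot f^a=\delta_{ab}$. We set $\sigma=\sum\psi_jv^j+\sum\theta_af^a$, where $\psi\in\T^{n-d}$ and $\theta$ ranges over a small ball. Then $N$ does not depend on $\psi$ either. So the actions $I=(v^j\cdot L,C_3)$ are integrals of $N$. The remaining canonical variables are $Y=(f^a\cdot L,\theta,u)$.

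We fix an integer $K>4+\max r(k^a)$ and put $\mu=t^{2K}$. We parametrize the values of $I$ by $\eta=\sum\eta_jv^j$ and $\rho>0$, as follows:
$$\nu(L^*)=\nu^0+t\eta,\qquad L=L^*+\sum_aJ_ak^a,\qquad C_3=\sum L_i^*-t^4\rho^2.$$
For fixed $I$, the variable $J_a$ is conjugate to $\theta_a$. The full parameter is $\xi=(\eta,\rho,m,\delta)$. We work on the domain $J=t^4J'$, $u=t^2u'$, with $J'$ and $u'$ in fixed small balls. There the eccentricities are of order $t^2$, and the remainder in \eqref{remainder} is $O(t^M)$. All terms $O(t)$ below are analytic in $t$, in $\xi$ and in the scaled variables.

By (H1) and \eqref{size}, every harmonic $k\ne0$ is $O(t^{2K+6})$, or else $O(\mu^2)$. In orthonormal eigenbases of $\tilde{\cA}$ and $\tilde{\cB}$ we thus have
\begin{equation}\label{expansion}
N=F_{Kep}+\mu h_1(L)+\mu\delta_1C_3-\mu gR-\mu\sum_{j<n}g_j|\tilde x_j|^2+\mu\sum_{j\le n}s_j|\tilde y_j|^2+t^{2K+4}O(t).
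\end{equation}

Let $E(k)=K(s(k)-1)+r(k)$ and $E_a=E(k^a)$. Then $E_a\ge K+3$, and the harmonic $k$ is $O(t^{2E(k)})$. Since the basis is dominant, a harmonic which depends on $\theta_a$ is either a multiple of $k^a$ or has $E(k)>E_a$. Hence
\begin{equation}\label{force}
\partial_{\theta_a}N=t^{2E_a}\bigl(\partial_{\theta_a}W_a(\theta_a;J',u')+O(t)\bigr),
\end{equation}
where $W_a$ does not depend on the other angles $\theta_b$. We write $W_a(\theta_a)$ for its value at $J'=u'=0$. If $r(k^a)>0$, and $S$ is the support of $k^a$, then
\begin{equation}\label{pendulum}
W_a(\theta_a)=2\rho^{r(k^a)}\Bigl(\prod_{i\in S}m_i\Bigr)\operatorname{Re}\bigl(P_{k^a}(\hat z)e^{\ii\theta_a}\bigr).
\end{equation}
If $r(k^a)=0$, then $W_a$ is $\prod_{i\in S}m_i$ times a function of $\theta_a$ which is independent of $\xi$. We assume that
\begin{itemize}
\item[(H2)] for almost every $m$, each $W_a$ has a non-degenerate maximum $\theta_a^0$.
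\end{itemize}

Put $c_a=-W_a''(\theta_a^0)>0$. Let $\Gamma$ be the Gram matrix of the $k^a$ for the scalar product $\sum3k_ik'_i/(m_ia_i^2)$. For a given $E$, project the $k^a$ with $E_a=E$ orthogonally to those with $E_a<E$, and let $\Gamma_E$ be the Gram matrix of the projections. The \emph{libration frequencies} $\beta_a$, for $E_a=E$, are the square roots of the positive eigenvalues of $\Gamma_E\operatorname{diag}(c_a)_{E_a=E}$. Note that $E_a=E_b$ exactly when $k^a$ and $k^b$ have the same weight. Our last assumption is that
\begin{itemize}
\item[(H3)] near almost every $m$, the $\beta_a$ of each given weight are linearly independent analytic functions of $m$; for the weight $(3,0)$, they remain independent modulo the span of $g_1,\dots,g_n,s_1,\dots,s_{n-1}$.
\end{itemize}

\subsection{The Equilibrium and its Normal Dynamics}
We call $\xi$ \emph{simple} if the maxima in (H2) exist, and if for each $E$ the following numbers are non-zero and have distinct absolute values: the $\beta_a$ with $E_a=E$, together with $g-g_j$ $(j<n)$ and $g+s_j$ $(j\le n)$ when $E=2K$. By (H3) and Proposition \ref{secular}, almost every $\xi$ is simple. So is almost every $\xi$ with $\delta=0$.

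\begin{prop}\label{equilibrium}
Near a simple $\xi$, and for small $t$, the reduced system $N(I,\cdot)$ has an elliptic equilibrium $Y^*$, at which $J'$, $u'$ and $\theta-\theta^0$ are $O(t)$ and $y=0$. The $3n$ tangential and normal frequencies have the form
\begin{equation}\label{frequencies}
\omega_i=\omega_i^*+t^{d_i}\bigl(\omega_i^0(\xi)+O(t)\bigr).
\end{equation}
The $\omega_i^*$ are constants, which vanish except for the angles $\psi_j$. Up to the signs of the normal frequencies, the other data are
$$\begin{array}{c|ccccc}
&\psi_j&\varpi&\tilde x_j\ (j<n)&\tilde y_j\ (j\le n)&\text{librations}\\\hline
d_i&1&2K&2K&2K&E_a\\
\omega_i^0&\eta_j&g+\delta_1&g-g_j&g+s_j&\beta_a
\end{array}$$
The functions $1,\omega_1^0,\dots,\omega_{3n}^0$ of $\xi$ are linearly independent.
\end{prop}

\begin{proof}
Let $\mathcal Q(u)=\sum(g-g_j)|\tilde x_j|^2+\sum(g+s_j)|\tilde y_j|^2$. By \eqref{expansion} and \eqref{force}, and since $k^a\cdot\nu(L^*)=0$, we have at $t=0$
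$$t^{-4}\partial_JN=-\Gamma J',\qquad t^{-2K-2}\partial_uN=\nabla\mathcal Q(u'),\qquad t^{-2E_a}\partial_{\theta_a}N=\partial_{\theta_a}W_a.$$
This system is triangular and non-degenerate, so the implicit function theorem gives $Y^*$. By uniqueness and evenness, $y=0$ at $Y^*$. There $\dot\sigma=\nu^0+t\eta+O(t^4)$ and $\dot\varpi=\mu(g+\delta_1+O(t))$. This gives the tangential frequencies.

The same two formulas give the second derivatives at $Y^*$:
$$N_{JJ}=-\Gamma+O(t),\qquad N_{uu}=t^{2K}(\mathcal Q''+O(t)),\qquad N_{\theta_a\theta_a}=-t^{2E_a}(c_a+O(t)),$$
$$N_{Ju}=O(t^{2K-2}),\qquad N_{J\theta_a}=O(t^{2E_a-4}),\qquad N_{u\theta_a}=O(t^{2E_a-2}),$$
and $N_{\theta_a\theta_b}=O(t^{2\max(E_a,E_b)+1})$ for $a\ne b$. The eigenvalues $X$ of the linearized system are the roots of $\det(N''-X\mathcal J)$, where $\mathcal J$ is the symplectic matrix.

Fix $E\in\{2K,E_1,\dots,E_d\}$ and put $X=t^EX'$. Divide the row and the column of $\theta_a$ by $t^{\min(E_a,E)}$, and those of $u$ by $t^{\min(2K,E)/2}$. All the mixed derivatives listed above then tend to zero with $t$. For $N_{u\theta_a}$ this uses $E_a\ge K+3$. In the limit, the block of $u$ is $-X'\mathcal J$, $\mathcal Q''-X'\mathcal J$ or $\mathcal Q''$, according as $E<2K$, $E=2K$ or $E>2K$. After elimination of $J$, the block of $\theta$ is
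$$-\operatorname{diag}\bigl(c_a\mathbf 1_{E_a\le E}\bigr)-X'^2\,\Pi\,\Gamma^{-1}\Pi,$$
where $\Pi$ projects onto the coordinates with $E_a\ge E$. On these coordinates, the inverse of $\Pi\Gamma^{-1}\Pi$ is the Gram matrix of the projections orthogonal to the $k^a$ with $E_a<E$. So the determinant of this block is a non-zero monomial in $X'$ times $\det(X'^2+\Gamma_E\operatorname{diag}c_a)$.

The non-zero roots of the limit are simple, so they continue analytically in $(t,\xi)$. They remain imaginary, because the spectrum is symmetric under $X\mapsto-\bar X$. As $E$ varies we obtain all the $2(d+2n-1)$ eigenvalues. This proves \eqref{frequencies}.

Consider now a linear relation among $1$ and the $\omega_i^0$. Each of the variables $\eta_j,\delta_1,\delta_2$ occurs in exactly one frequency, which therefore has coefficient zero. A libration frequency of weight $(s,r)$ is homogeneous of degree $r/2$ in $\rho$ and of degree $(s-1)/2-r/4$ in $m$. The remaining secular frequencies have the degrees of the weight $(3,0)$. So the relation splits according to the weights. By (H3), it reduces to
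$$\sum_{j<n}u_j(g-g_j)+\sum_{j<n}v_j(g+s_j)=0.$$
By Proposition \ref{secular}, all the $u_j$ and $v_j$ equal one number $c$, and $2(n-1)c=-c$. Hence $c=0$.
\end{proof}

We say that a bound is \emph{polynomial} if it has the form $Ct^{\pm b}$ with $b$ independent of $M$. The constant $C$ may depend on $M$. By Proposition \ref{equilibrium}, the normal eigenvalues and their differences have polynomial lower bounds. Since $N''$ is bounded, the spectral projections have polynomial upper bounds.

\subsection{Continuation and Linear Stability of the Periodic Orbits}

\begin{prop}\label{periodic}
Assume (H1)--(H3), and let $\Lambda$ be complete. Then conclusion (2) of Theorem \ref{A} holds with $\nu^*=\nu^0$.
\end{prop}

\begin{proof}
Take a simple $\xi$ with $\delta=0$. After reduction by the rotations, $Y^*$ is a periodic orbit of $N$, with bounded period $T$. Its multipliers are $e^{\pm\ii\omega_iT}$, where $\omega_i$ runs over the normal frequencies. Their distances from each other and from $1$ have polynomial lower bounds.

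On the given energy level, the return maps of $F\circ\Phi$ and of $N$ to $\{\psi=0\}$ are analytic on a complex ball of polynomial radius. They differ there by $t^M$ times a polynomially bounded factor. For $M$ large, the contraction principle gives a unique nearby fixed point for $F\circ\Phi$, and each old multiplier has exactly one new multiplier near it. The spectrum of a real symplectic map is symmetric with respect to the unit circle, so the new multipliers lie on it. By uniqueness, the orbit lies in $y=0$.

Along the orbit $x=t^2e^{\ii\varpi}(\rho\hat x+O(t))$, and $\hat x$ is positive. Hence
\begin{equation}\label{locked}
e_i\asymp t^2,\qquad\varpi_i=\varpi+O(t),\qquad l=\sum\psi_jv^j+\sum\theta_a^0f^a+O(t).
\end{equation}
The integers $k\cdot v^j$ all vanish exactly when $k\in\Lambda$. This gives the statement on the critical arguments.
\end{proof}

\section{Invariant KAM Tori around the Relative Equilibria}\label{S6}

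\subsection{A KAM Theorem with Parameters}
We use the theorem of hypothetical conjugacy \cite{Fe}, with constants that are polynomial in the Diophantine constant. We recall how this form follows from the scheme of \cite{Po}.

\begin{theo}\label{KAM}
Fix integers $f,\ell\ge1$, a number $\tau>f$, and a compact cube $\Xi$ of parameters. There is $\kappa$ such that, for every $h>0$, the following holds when $\gamma$ is small enough. Let $\omega(\xi)\cdot A+H_0(A,\varphi;\xi)$, with $(A,\varphi)\in\R^f\times\T^f$, be real analytic on the complex domain
$$|A|<1,\qquad|\operatorname{Im}\varphi|<h,\qquad\operatorname{dist}(\xi,\Xi)<\gamma,$$
and suppose that $|\omega|\le\gamma^{-1}$ and $|H_0|\le\gamma^\kappa$ there. Then there are maps $\omega_\infty$ on $\Xi$ and $U$ on $\T^f\times\Xi$, which are $\gamma$-close in $C^\ell$ to $\omega$ and to $(0,\varphi)$, with the following property. If
\begin{equation}\label{dio}
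|k\cdot\omega_\infty(\xi)|\ge\gamma|k|^{-\tau}\quad\text{for all }k\in\Z^f\setminus\{0\},
\end{equation}
then $U(\cdot,\xi)$ parametrizes an invariant Lagrangian torus with linear flow of frequency $\omega_\infty(\xi)$.
\end{theo}

\begin{proof}
Let $\|\cdot\|_j$ be the supremum of the $\xi$-derivatives of order at most $\ell$, for $\xi\in\Xi$, $|A|<r_j$ and $|\operatorname{Im}\varphi|<h(1+2^{-j})/2$. Suppose that $\|H_j\|_j\le r_j\epsilon_j$. Initially $r_0=1$ and $\epsilon_0=C\gamma^{\kappa-\ell}$. Let $Q=\sum Q_ke^{\ii k\cdot\varphi}$ be the part of $H_j$ affine in $A$, truncated at $|k|\le K_j=C2^j|\log\epsilon_j|$. Fix a smooth function $\zeta$ which vanishes near $0$ and equals $1$ outside $(-\frac12,\frac12)$. Let $\phi^u$ be the flow of
$$\chi=\sum_{k\ne0}\frac{\zeta(\gamma^{-1}|k|^\tau k\cdot\omega_j)}{\ii k\cdot\omega_j}\,Q_ke^{\ii k\cdot\varphi}.$$
For every $\xi\in\Xi$ we define
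$$\omega_{j+1}=\omega_j+\partial_AQ_0,\qquad H_{j+1}=(H_j-Q)\circ\phi^1+\int_0^1\{(1-u)Q_0+uQ,\chi\}\circ\phi^u\,du.$$

Each $\xi$-derivative of a divisor costs only fixed powers of $\gamma^{-1}$ and $|k|$. So with $r_{j+1}=\sqrt{\epsilon_j}\,r_j$, the estimates of the KAM step in \cite[\S4]{Po} hold with $\epsilon_{j+1}=C^{j+1}\gamma^{-c}\epsilon_j^{3/2}$, where $c$ depends only on $\ell$. For $\kappa$ large, the frequencies and the composed maps restricted to $A=0$ converge in $C^\ell$, with the stated bounds.

We have $|\omega_\infty-\omega_j|\le C\epsilon_j\le\gamma/(2K_j^{\tau+1})$. Hence, if $\xi$ satisfies \eqref{dio}, all the factors $\zeta$ equal $1$ at $\xi$. Every step is then a true conjugacy, up to an additive constant, and the limit torus is invariant.
\end{proof}

We also use the following standard estimate \cite{Py}. Suppose that on a cube the derivatives of $G$ of orders $1$ to $\ell+1$ are bounded by $C$, and that $\max_{1\le|\alpha|\le\ell}|\partial^\alpha G|\ge c>0$ everywhere. Then the set $\{|G|<\epsilon\}$ has measure at most $C'\epsilon^{1/\ell}$, where $C'$ depends only on $c,C,\ell$ and the cube.

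\subsection{Application to the Resonant Normal Form}

\begin{prop}\label{tori}
Assume (H1)--(H3). Then conclusion (1) of Theorem \ref{A} holds with $\nu^*=\nu^0$, and the motions satisfy \eqref{locked}.
\end{prop}

\begin{proof}
Fix a simple parameter. The analytic functions $1,\omega_i^0$ are linearly independent. So there are a small cube $\Xi$ around it, an integer $\ell$ and a number $c>0$ such that
\begin{equation}\label{russmann}
\max_{1\le|\alpha|\le\ell}|\partial^\alpha(X\cdot\omega^0)|\ge c|X|\quad\text{on }\Xi,\text{ for all }X\in\R^{3n}.
\end{equation}
These do not depend on $M$. We put $\tau=(3n+1)\ell$ and $\bar d=\max d_i$.

\emph{Step 1: Normal coordinates.} Let $\Pi_i(\xi)$ be the spectral projections of the linearized system. At the centre of $\Xi$, choose a real symplectic matrix $\mathcal T$ which diagonalizes the quadratic part of $N$. Transport it along the segments issuing from the centre, by the equation $\mathcal T'=\sum_i\Pi_i'\Pi_i\mathcal T$. This transport is symplectic and carries eigenvectors to eigenvectors.

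For real $\xi$, the squared length of a symplectically normalized eigenvector is comparable to the norm of its projection. Hence $\mathcal T$ and $\mathcal T^{-1}$ are polynomially bounded. By variation of constants, the same is true on a complex neighbourhood of $\Xi$ of polynomial radius.

We now regard $(\eta,\rho)$ as functions of $I$; their derivatives are $O(t^{-4})$. For fixed $I$, the substitution $Y=Y^*(I)+\mathcal T(I)Z$ is affine and symplectic. It becomes a symplectic map in all the variables once the angles $(\psi,\varpi)$ are shifted by a polynomial of degree two in $Z$. The coefficients of this polynomial are real analytic and polynomially bounded. In complex notation for $Z$,
$$N=N^*(I)+\sum\omega_i(I)|Z_i|^2+O(t^{-b}|Z|^3),$$
where $b$ is independent of $M$.

\emph{Step 2: The KAM theorem.} Introduce further parameters $\iota_i\in[2,3]$, and set
$$I=I(\xi)+t^{2B}A',\qquad|Z_i|^2=t^{2B}(\iota_i+A_i'').$$
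Let $\varphi\in\T^{3n}$ be the angles conjugate to $A=(A',A'')$. Let $\gamma\le t^{\bar d+1}$ be a power of $t$, independent of $M$, which is small compared with all the polynomial bounds above. After subtraction of a constant and division by $t^{2B}$, the Hamiltonian $F^\delta\circ\Phi$ becomes
$$\omega(\xi)\cdot A+O(t^{B-b})+O(t^{M-2B})$$
on a domain as in Theorem \ref{KAM}, after enlarging $b$ if necessary. We choose $B$, and then $M$, so large that both errors are $o(\gamma^\kappa)$. Theorem \ref{KAM}, with $\ell+1$ derivatives, then applies for small $t$.

\emph{Step 3: Measure.} The vector $\omega_\infty(\xi,\iota)$ still has the form \eqref{frequencies} in $C^{\ell+1}$. For $k\ne0$, put $X_i=k_it^{d_i}$, so that $|X|\ge t^{\bar d}$. Then
$$k\cdot\omega_\infty=\mathrm{const}+X\cdot\bigl(\omega^0+O(t)\bigr).$$
By \eqref{russmann}, the parameters $(\xi,\iota)$ which violate \eqref{dio} have measure at most
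$$C\sum_{k\ne0}\bigl(\gamma t^{-\bar d}|k|^{-\tau}\bigr)^{1/\ell}=O(t^{1/\ell}).$$

By Fubini's theorem, the following holds for all $m$ in the projection of $\Xi$, outside a set of measure $O(t^{1/\ell})$: for some $\delta$, the good values of $(\eta,\rho,\iota)$ have positive measure. For fixed $(m,\delta)$, the variables $(\eta,\rho,\iota,\varphi)$ are coordinates in the phase space. In them, the family of embeddings $U$ is $C^1$-close to the identity. So the invariant tori fill a set of positive measure.

By Lemma \ref{commute}, these tori are invariant for $F$. On them \eqref{locked} holds, and the frequencies of $\psi$ are rationally independent. This gives the statement on the critical arguments. Finally, the projections of finitely many cubes $\Xi$ cover $(0,1)^n$ up to an arbitrarily small measure. Hence the conclusion holds for most small masses.
\end{proof}

\section{Regular Resonances}\label{S7}

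\begin{prop}\label{density}
Let $1\le d\le n-1$. Consider the integer $d\times n$ matrices of rank $d$, with entries in $[-X,X]$, for which the integer vectors in the row space form a resonance. The proportion of them for which this resonance is regular tends to $1$ as $X\to\infty$.
\end{prop}

\begin{proof}
These matrices form a positive proportion of all matrices, so we may count among all of them. Let $V_i$ be the columns. With probability tending to one, all maximal minors are non-zero. The circuits then correspond to the sets $T$ of $d-1$ columns, and have the entries $\det(V_T,V_i)/\gamma_T$, where $\gamma_T$ is the greatest common divisor of these determinants. Their orders are $|Q_T|/\gamma_T$, with $Q_T=\det(V_T,\sum_iV_i)$. The polynomials $Q_T$ are non-zero and pairwise non-proportional.

The integer $\gamma_T$ divides the values of two coprime polynomials. By Ekedahl's sieve \cite{Pn}, the upper density of the points where two such values have a common prime factor larger than $Y$ tends to zero as $Y\to\infty$. High powers of a fixed prime are rare as well. So the $\gamma_T$ are bounded outside a set of arbitrarily small upper density. When they are bounded, irregularity implies one of finitely many non-trivial polynomial equations, whose solutions have density zero.
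\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
List the circuits by increasing weight, and keep those which are independent of their predecessors. Every discarded circuit is a combination of basis vectors of smaller weight. Every vector not proportional to a circuit is a combination of circuits with smaller supports. So the basis is dominant, and (H1) holds.

By Theorem \ref{nonvanishing}, there is a Diophantine $\nu^0\in\cC_\Lambda$, arbitrarily close to $\nu^*$, at which all the $p_{k^a}$ are non-zero. Proposition \ref{secular} and \eqref{pendulum} then give (H2). There is at most one libration frequency of each weight, and none of weight $(3,0)$, so (H3) holds. Propositions \ref{periodic}, \ref{tori} and \ref{density} complete the proof.
\end{proof}

\section{Extensions to Resonances of Laplace Type}\label{S8}

\subsection{Arbitrary Systems of Laplace Relations}
We shall embed $\Lambda$ in a complete resonance. This resonance cannot always be taken regular: the relation $\nu_1-2\nu_2+\nu_3=0$ forces two circuits to have the same weight. To separate their libration frequencies we use the following lemma.

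\begin{lem}\label{open}
On a good line in $\R^n$, for all $\nu$ outside a discrete set, the map $[m]\mapsto[\hat z(m)]$ between projective spaces is a local diffeomorphism at almost every $m$.
\end{lem}

\begin{proof}
We normalize by $L_n=z_n=1$, and differentiate $\cA z=gz$ at $L^\infty$. There $g=0$ and $z_i=\kappa_i:=w'_{in}/w_{in}$. For $i,j<n$ we find
$$w_{in}\frac{\partial z_i}{\partial L_j}=\kappa_iw_{jn}(1-\kappa_j^2)-\mathbf 1_{i\ne j}\,\bigl(w_{ij}\kappa_i-w'_{ij}\kappa_j\bigr).$$
The determinant is a non-zero rational function of the $w_{ij},w'_{ij}$, regarded as free variables. Indeed, if the $\kappa_i\in(0,1)$ are distinct, we can choose $w_{ij},w'_{ij}$ so as to cancel the two entries $(i,j)$ and $(j,i)$.

The classical identities
$$b^{(0)}_{1/2}=(1+\alpha^2)b^{(0)}_{3/2}-2\alpha b^{(1)}_{3/2},\qquad\partial_\alpha b^{(0)}_{1/2}=b^{(1)}_{3/2}-\alpha b^{(0)}_{3/2},\qquad 3b^{(0)}_{3/2}=2(\alpha+\alpha^{-1})b^{(1)}_{3/2}-b^{(2)}_{3/2}$$
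and Lemma \ref{independence} show that the $w_{ij},w'_{ij}$ are algebraically independent along the line. So the determinant has only isolated zeros on it. The lemma follows by analyticity in $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
After a small displacement in $\cC_\Lambda$ and a change of units, we may assume that $\nu^*=(p_1,\dots,p_n)$ is an integer vector. The line $\nu_i=p_i+u$ lies in $\Lambda^\perp$. It is good, because the roots $-\frac12(p_i+p_j)\pm\frac\ii2(p_i-p_j)$ of $\nu_i^2+\nu_j^2$ determine the pair $\{i,j\}$.

Let $q_0=2\prod_{i<j}(p_i-p_j)$, let $q$ be a large power of $q_0$, and let $p_0\equiv1\pmod{q_0}$. We can arrange that $u=p_0/q$ is as small as we wish and that Lemma \ref{open} applies at $\nu^0=\nu(u)$. The integers $\tilde p_i=q\nu_i^0=p_0+qp_i$ are pairwise coprime: a common prime factor of two of them would divide $q_0$, and then $p_0$.

Let $\Lambda'\supset\Lambda$ be the complete resonance orthogonal to $\nu^0$. Its circuit on the pair $i<j$ has order $q(p_i-p_j)$. It is a combination of the circuits $k^i,\dots,k^{j-1}$, where $k^i$ is the circuit on $\{i,i+1\}$. So the $k^i$ form a dominant basis, and (H1) holds for $\Lambda'$. The case $s=2$ of Theorem \ref{nonvanishing} and Proposition \ref{secular} give (H2).

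It remains to verify (H3). The equation $\cA z=gz$ is linear in $(L,g)$. By Lemma \ref{open}, its solutions form a line for all $z$ in an open set. So the masses are given, up to a common factor, by polynomials $m_i(z)$ of degree $n$.

Consider the indices $i_1<i_2<\cdots$ for which $k^i$ has a given order $r\ge q$. The two-body polynomials $P_{k^i}$ have real coefficients. So, up to a common factor, the corresponding $\beta_a^2$ are the eigenvalues of
$$\mathcal M(z)\operatorname{diag}\bigl(\pm P_{k^i}(z)\bigr),\qquad\mathcal M=\Gamma_E\operatorname{diag}(m_im_{i+1}).$$
The principal minors of $\mathcal M$ are non-zero rational functions of $z$, and their degrees are bounded in terms of $n$.

We restrict to the curve $z_i=\epsilon^iz_i^0$, with generic $z^0$. The orders of these minors at $\epsilon=0$ lie in $[-C,C]$, where $C$ depends only on $n$. The order of $P_{k^i}(z)$ is exactly $ri$, since $p_{k^i}\ne0$. Take $q>4C$. Then a single principal minor dominates the $h$-th elementary symmetric function of the eigenvalues, and this function has order within $C$ of $r(i_1+\dots+i_h)$. The successive differences of these orders increase strictly. By the Newton polygon, the eigenvalues have pairwise distinct orders in $\epsilon$. Their square roots are therefore linearly independent.

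A linear relation among the $\beta_a$ would continue analytically to this curve. So there is none, and (H3) holds. We now apply Propositions \ref{periodic} and \ref{tori} to $\Lambda'$. For $k\in\Lambda$ we have $\sum k_i=0$, and so $k\cdot\lambda=k\cdot l+O(t|k|)$ by \eqref{locked}.
\end{proof}

\subsection{The Libration of Laplace}

\begin{proof}[Proof of Theorem \ref{C}]
The resonance has a single circuit, of weight $(3,0)$, so (H1) holds. Let
$$\phi_1=p\lambda_1-(p+1)\lambda_2,\qquad\phi_2=q\lambda_2-(q+1)\lambda_3.$$
On $\cC_\Lambda$ these two angles have the same Keplerian frequency $\Delta$, which vanishes at $\nu^*$. We choose a Diophantine $\nu^0$ close to $\nu^*$ with $\Delta>0$.

The potential $W$ is the non-constant part of $N_2$ at $x=y=0$. It comes from brackets of harmonics of order zero or one of $f_{12},f_{23},f_{13}$. The hypothesis on $p$ and $q$ says that $\nu_1^*/\nu_3^*$ is not of the form $(h+1)/h$. So the only divisors which tend to zero as $\nu^0\to\nu^*$ are those of $\pm\phi_1$ and $\pm\phi_2$.

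These two harmonics interact through the terms of $F_{pert}$ linear in $e_2$ (see \cite{MD}), namely
$$-\frac{m_1m_2}{a_2}\,B\,e_2\cos(\phi_1+\varpi_2)+\frac{m_2m_3}{a_3}\,A\,e_2\cos(\phi_2+\varpi_2),$$
where
$$A=\tfrac12(2q+2+D)b^{(q)}(\alpha_{23}),\qquad B=\tfrac12(2p+1+D)b^{(p)}(\alpha_{12})-\mathbf 1_{p=1}\,\alpha_{12}^{-1/2}.$$
Both coefficients are positive near $\nu^*$. For $p=1$ this follows from $\frac12(3+D)b^{(1)}>2\alpha=\alpha^{-1/2}$ at $\alpha=2^{-2/3}$.

Write these terms as $\bar x_2V+x_2\bar V$. Then $V$ rotates with frequency $-\Delta$. It forces the eccentricity $x_2=\mu V/\Delta$, and contributes $|V|^2/\Delta$ to $N_2$. Hence, in $C^2$,
$$W=m_1m_2m_3\Bigl(-\frac{c\,AB}{\Delta}\cos(\phi_1-\phi_2)+O(1)\Bigr),$$
where $c>0$ stays away from zero. For $\nu^0$ close to $\nu^*$, the function $W$ has a non-degenerate maximum at $\phi_1-\phi_2=\pi+O(\Delta)$. This gives (H2).

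The square of the libration frequency is a constant multiple of $m_1m_2m_3\sum_{i\le3}k_i^2/(m_ia_i^2)$. This is a quadratic form of rank three which vanishes at $L^\infty$. So its square root is not holomorphic at $L^\infty$, whereas all the $g_i$ and $s_i$ are. This gives (H3), and Proposition \ref{tori} completes the proof.
\end{proof}

\begin{question}
Does conclusion (1) of Theorem \ref{A}, without the alignment of the pericentres, hold for every resonance?
\end{question}

\end{document}
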